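\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Complementary series and asymptotic Schur relations for all hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Knapp--Stein operator on the boundary of a hyperbolic group is positive and injective for all small values of its parameter, as Boyer and Picaud suspected. Every non-elementary hyperbolic group, with or without property (T), therefore has a complementary series of irreducible non-tempered unitary representations. We show that they satisfy asymptotic Schur relations for all vectors. These relations come from a limit theorem for the joint distribution of matrix coefficients, which holds for complex parameters and on a continuous scale of Hilbert spaces. Positivity is deduced from a theorem on Riesz kernels of Ahlfors regular metric spaces.
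\end{abstract}

\subjclass{Primary 43A65; Secondary 20F67, 22D10, 31E05}
\maketitle

\section{Introduction}

\subsection{Vocabulary}
A representation of a discrete group is \emph{Hilbertian} if it acts by bounded operators on a Hilbert space, and \emph{unitarizable} if it is unitary for some equivalent Hilbert norm. It is \emph{irreducible} if its only closed invariant subspaces are $0$ and the whole space. A unitary representation is \emph{tempered} if it is weakly contained in the regular one. Inner products are linear in the first variable.

\subsection{Complementary series in the dual of a group}
The unitary dual of a simple Lie group of rank one contains an interval of non-tempered spherical representations, the complementary series. This interval stops short of the trivial representation when the group has property (T), but it is never empty \cite{Ko}.

For a general hyperbolic group, the tempered end of such an interval should be the boundary representation studied in \cite{BM,Ga,BG}. Boucher \cite{Bou1} and Boyer and Picaud \cite{BP} constructed candidates for the other points. These are unitary representations provided an explicit integral operator is positive, and the Schur relations that \cite{BP} obtains for them take this positivity as a hypothesis. We show that the hypothesis always holds near the tempered end, and we extend the relations.

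\subsection{The spherical boundary representations}
We work in the setting of \cite{BP}. A non-elementary hyperbolic group $\Gamma$ acts isometrically, properly and cocompactly on a proper, roughly geodesic, $\epsilon$-good hyperbolic space $(X,d)$; see Section \ref{sec:prelim}. We call this a \emph{good action}. Every non-elementary hyperbolic group has one \cite{BHM,NS}.

Fix $o\in X$, and write $|\gamma|=d(o,\gamma o)$, $\ol X=X\cup\partial X$, and $(\cdot,\cdot)$ for the Gromov product at $o$. Let $Q$ be the exponential growth rate of the orbit. The boundary has the metric $\rho=e^{-\epsilon(\cdot,\cdot)}$, of dimension $D=Q/\epsilon$. Its normalized Hausdorff measure $\nu$, the Patterson--Sullivan measure, satisfies
\begin{equation}\label{ahlfors}
K^{-1}r^D\le \nu(B(\xi,r))\le Kr^D\qquad(0<r\le1)
\end{equation}
for some $K\ge1$. For $z\in\mathbb C$ and $v\in L^2=L^2(\partial X,\nu)$ put
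\[
\pi_z(\gamma)v(\xi)=\Big(\frac{d\gamma_*\nu}{d\nu}(\xi)\Big)^{\frac12+z}v(\gamma^{-1}\xi),
\qquad \phi_z(\gamma)=\langle\pi_z(\gamma)\one,\one\rangle .
\]

\subsection{Intertwiner and Riesz operator}
For $\Re z>0$ the Knapp--Stein operator
\[
\I_zv(\xi)=\int_{\partial X}\frac{v(\eta)}{\rho(\xi,\eta)^{(1-2z)D}}\,d\nu(\eta)
\]
is bounded on $L^2$ and intertwines $\pi_z$ with $\pi_{-z}$. For real $t>0$, set $\sigma_t=\I_t\one$. The Riesz operator is $\RR_t=\sigma_t^{-1}\I_t$. It is self-adjoint on $L^2(\sigma_t\nu)$, and positive there exactly when $\I_t$ is positive on $L^2$.

\subsection{A scale of representations}
Let $|\I_z|=(\I_z^*\I_z)^{1/2}$, with $|\I_z|^0=\mathrm{Id}$. For $0\le a\le2$, let $\E_{z,a}$ be the separated completion of $L^2$ for the form
\[
\langle v,w\rangle_{z,a}=\langle v,|\I_z|^aw\rangle .
\]
We shall see that $\pi_z$ acts on $\E_{z,a}$ by bounded operators, and that $\I_z$ and $|\I_z|^a$ extend to bounded maps $\E_{z,a}\to L^2$. The spaces of \cite{BP} are $\E_{t,0}=L^2$, $\E_{t,2}=\mathcal K_t$ and, when $\I_t$ is positive, $\E_{t,1}=\HH_t$. (There one completes the span of $\pi_t(\Gamma)\one$, which is dense in $L^2$ by \cite[Section 6]{BP}.)

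For $s>0$, the Sobolev space $H^s\subset L^2$ is defined by the norm
\[
\|v\|_{H^s}^2=\|v\|_2^2+\iint\frac{|v(\xi)-v(\eta)|^2}{\rho(\xi,\eta)^{D+2s}}\,d\nu(\xi)d\nu(\eta),
\]
and $H^{-s}$ is the completion of $L^2$ for the dual norm.

\subsection{Results}
Let $S_m=\{\gamma: m\le|\gamma|<m+1\}$. A sequence $(\mu_n)$ of finitely supported probability measures on $\Gamma$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $\sup_n\sum_{m\ge0}e^{Qm}\max_{S_m}\mu_n<\infty$, where $\max_\emptyset=0$;
\item[(A2)] the image of $\mu_n$ under $\gamma\mapsto(\gamma o,\gamma^{-1}o)$ converges weakly to $\nu\otimes\nu$ on $\ol X\times\ol X$.
\end{itemize}
The weights $\beta_{n,R}$ of \cite{BG,BP} are admissible once divided by their total mass, which tends to $1$. So are the explicit weights
\begin{equation}\label{patterson}
\mu_n(\gamma)=P_n^{-1}e^{-Q|\gamma|}\one_{\{|\gamma|\le n\}},\qquad P_n=\sum_{|\gamma|\le n}e^{-Q|\gamma|},
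\end{equation}
by Lemma \ref{lem:equi}. Our main result holds for every good action.

\begin{theorem}\label{thm:main}
There is $t_0\in(0,\frac14]$, depending only on $D$ and $K$, such that the following holds for $0<t,t'\le t_0$.
\begin{enumerate}
\item The operator $\I_t$ is positive and injective, and $\HH_t=H^{-tD}$ with equivalent norms.
\item The representation $(\pi_t,\HH_t)$ is unitary, irreducible and infinite dimensional.
\item For every admissible $(\mu_n)$, all $f,g\in C(\ol X)$, all $v,w\in\HH_t$ and all $v',w'\in\HH_{t'}$,
\begin{multline*}
\lim_{n\to\infty}\sum_\gamma\mu_n(\gamma)f(\gamma o)g(\gamma^{-1}o)
\frac{\langle\pi_t(\gamma)v,w\rangle_{\HH_t}}{\phi_t(\gamma)}\,
\frac{\ol{\langle\pi_{t'}(\gamma)v',w'\rangle}_{\HH_{t'}}}{\phi_{t'}(\gamma)}\\
=\langle g\,\RR_tv,\RR_{t'}v'\rangle\,\langle f\,\I_{t'}w',\I_tw\rangle .
\end{multline*}
\end{enumerate}
\end{theorem}

In \cite[Theorem 1.3]{BP}, the formula in (3) is proved assuming positivity, and only for $w,w'$ in certain dense subspaces. Part (1) provides the interval of positivity whose existence is suspected in \cite[Section 1.7]{BP}.

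Part (3) is a case of the next theorem, in which the parameter need not be small or real and no positivity is required. To $\Re z>0$, $a\in[0,2]$ and $v,w\in\E_{z,a}$ we attach the normalized coefficient and its boundary model
\begin{equation}\label{Phi}
\Phi(\gamma)=e^{(\frac12-z)Q|\gamma|}\langle\pi_z(\gamma)v,w\rangle_{z,a},\qquad
\Phi^\infty(\xi,\eta)=(\I_zv)(\eta)\,\ol{(|\I_z|^aw)(\xi)}.
\end{equation}

\begin{theorem}\label{thm:law}
Let $(\mu_n)$ be admissible. For $1\le j\le N$, let $\Phi_j,\Phi_j^\infty$ be attached to $\Re z_j>0$, $a_j\in[0,2]$ and $v_j,w_j\in\E_{z_j,a_j}$. Let $F:\ol X\times\ol X\times\mathbb C^N\to\mathbb C$ be continuous, with $|F(x,y,u)|\le C(1+|u|^2)$. Then
\[
\lim_{n\to\infty}\sum_\gamma\mu_n(\gamma)F\big(\gamma o,\gamma^{-1}o,(\Phi_j(\gamma))_j\big)
=\iint F\big(\xi,\eta,(\Phi_j^\infty(\xi,\eta))_j\big)\,d\nu(\xi)d\nu(\eta).
\]
In particular, for $f,g\in C(\ol X)$,
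\begin{equation}\label{schur}
\lim_{n\to\infty}\sum_\gamma\mu_n(\gamma)f(\gamma o)g(\gamma^{-1}o)\Phi_1(\gamma)\ol{\Phi_2(\gamma)}
=\langle g\,\I_{z_1}v_1,\I_{z_2}v_2\rangle\,\langle f|\I_{z_2}|^{a_2}w_2,|\I_{z_1}|^{a_1}w_1\rangle .
\end{equation}
\end{theorem}

For real $z_j$ and $a_j\in\{0,2\}$, formula \eqref{schur} is \cite[Theorem 1.2]{BP}, up to the change of normalization \eqref{spherical}.

The main new ingredient involves no group. In its statement, $H^{\pm s}$ are defined as above.

\begin{theorem}\label{thm:riesz}
Let $(Z,\rho)$ be a compact metric space of diameter at most $1$, and let $\nu$ be a Borel probability measure on $Z$ satisfying \eqref{ahlfors} with $D>0$. There is $s_0=s_0(D,K)\in(0,\frac D4]$ such that, for $0<s\le s_0$ and all $v\in L^2(Z,\nu)$,
\[
C^{-1}\|v\|_{H^{-s}}^2\le\iint\frac{v(\eta)\ol{v(\xi)}}{\rho(\xi,\eta)^{D-2s}}\,d\nu(\xi)d\nu(\eta)\le C\|v\|_{H^{-s}}^2,
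\]
with $C=C(s,D,K)$. The integral is strictly positive for $v\ne0$.
\end{theorem}

In \cite{BP,BPa}, irreducibility on $L^2$ and $L^p$ is reduced to the injectivity of $\I_t$. Near $t=0$ it now holds unconditionally.

\begin{coro}\label{cor:irr}
\leavevmode
\begin{enumerate}
\item For $\Re z>0$ and $0<a\le2$, the representation $(\pi_z,\E_{z,a})$ is irreducible.
\item For $0<|t|\le t_0$, the representation $\pi_t$ is irreducible on $L^2$, and on $L^p$ with $\frac1p=\frac12+t$.
\item For $0<t\le t_0$, the operator $\I_t$ is an isomorphism from $H^{-tD}$ onto $H^{tD}$. Hence the uniformly bounded representation $(\pi_{-t},H^{tD})$ of Boucher and \v Spakula \cite[Theorem 2]{BS} is unitarizable and irreducible.
\end{enumerate}
\end{coro}

The complementary series also remembers the parameter and the metric.

\begin{coro}\label{cor:rigid}
Let $0<t<\frac12$ be such that $\I_t$ is positive, for instance $t\le t_0$.
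\begin{enumerate}
\item The positive definite function $\varphi_t(\gamma)=\langle\pi_t(\gamma)\one,\one\rangle_{\HH_t}$ is comparable to $e^{-(\frac12-t)Q|\gamma|}$, and $(\pi_t,\HH_t)$ is not tempered. With $p_t=2/(1-2t)$, one has $\varphi_t\in\ell^p(\Gamma)$ for all $p>p_t$, but no non-zero coefficient of $\HH_t$ lies in $\ell^{p_t}(\Gamma)$.
\item Consider a second good action of $\Gamma$, with length $|\cdot|^\dagger$ and growth rate $Q^\dagger$, and a parameter $0<t^\dagger<\frac12$ at which its intertwiner is positive. If the two unitary representations are equivalent, then $t=t^\dagger$ and $Q|\gamma|-Q^\dagger|\gamma|^\dagger$ is bounded on $\Gamma$.
\end{enumerate}
\end{coro}

Finally, the dependence of $t_0$ on $K$ cannot be removed, even for groups with the Haagerup property.

\begin{prop}\label{prop:example}
For every $t\in(0,\frac12)$ there is a good action of a virtually free group, with $D=2$, for which $\I_t$ is not positive.
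\end{prop}

We do not determine the largest interval of positivity of a given action, and we do not treat the line $\Re z=0$.

\subsection{Comments on earlier work}
Positivity of $\I_t$ was known for rank one symmetric spaces, in the range found by Kostant \cite{Ko}, and for conditionally negative metrics \cite{Bou1,BP}. Boucher \cite{Bou2} relates it to positive definite functions on $\Gamma$. We know of no earlier result that applies to all hyperbolic groups.

There are related results for modified kernels. Gatto, Segovia and V\'agi \cite{GSV} and Marcos \cite{Ma} prove invertibility results for potentials of small order, whose kernels are built from an approximation of the identity. Boucher and \v Spakula \cite[Theorem 4]{BS} produce a positive definite kernel \emph{comparable} to $\rho^{2s-D}$, and obtain uniformly bounded representations. Positive definiteness does not pass to comparable kernels, and it is the exact kernel that intertwines $\pi_t$ and $\pi_{-t}$. We share with \cite{GSV,Ma} the use of almost orthogonality at small order. In an $n$-dimensional normed space, $\|x\|^{-p}$ is positive definite for $\max(0,n-3)<p<n$ \cite{Kol}; Theorem \ref{thm:riesz} is a metric counterpart of this fact.

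The scheme of proof of Theorem \ref{thm:law}, a uniform bound followed by a computation on continuous vectors, is that of \cite{BM,BG,BP}. It has recently been used at $t=0$ for lattices in semisimple groups \cite{BBP}. The bound on $L^2$ is due to Boyer \cite{Boy}. Its extension to $\HH_t$ was left open in \cite[Section 6.1]{BP}, and Lemma \ref{lem:interp} provides it.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the geometric facts we need and proves that the weights \eqref{patterson} are admissible. Section \ref{sec:inter} deals with the intertwiner and the spaces $\E_{z,a}$. Section \ref{sec:pos}, which can be read independently, proves Theorem \ref{thm:riesz}. Section \ref{sec:spec} contains the estimates on coefficients, and Section \ref{sec:proofs} the proofs of the other theorems and of the corollaries. The appendix proves Proposition \ref{prop:example}.

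\section{Preliminaries}\label{sec:prelim}

Positive constants $c,C$ may change from line to line. They depend only on the action, unless a subscript indicates otherwise. We write $A\asymp B$ for $cB\le A\le CB$.

\subsection{Good hyperbolic spaces}
The Gromov product is $(x,y)=\frac12(d(o,x)+d(o,y)-d(x,y))$, and hyperbolicity means that
\begin{equation}\label{hyp}
(x,y)\ge\min\{(x,u),(u,y)\}-\delta
\end{equation}
for some $\delta\ge0$. The space is \emph{roughly geodesic} if any two points are joined by a map from an interval that preserves distances up to a uniform additive constant. It is \emph{$\epsilon$-good} \cite{NS} if, for every base point, the Gromov product extends continuously to $\ol X\times\ol X$ and $e^{-\epsilon(\cdot,\cdot)}$ is a metric on $\partial X$.

By continuity, \eqref{hyp} holds on $\ol X$. Put $\beta_\xi(o,x)=2(\xi,x)-d(o,x)$. The following identities are immediate in $X$ and extend to $x\in\ol X$ and $\xi,\eta\in\partial X$:
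\begin{align}
(x,\gamma o)+(\gamma^{-1}x,\gamma^{-1}o)&=|\gamma|,\label{flip}\\
(\gamma^{-1}\xi,\gamma^{-1}\eta)&=(\xi,\eta)-\tfrac12\beta_\xi(o,\gamma o)-\tfrac12\beta_\eta(o,\gamma o).\label{conf}
\end{align}
The product $(x,y)$ is infinite only when $x=y\in\partial X$. By compactness, every $f\in C(\ol X)$ therefore satisfies
\begin{equation}\label{osc}
\mathrm{osc}_f(r):=\sup\{|f(x)-f(y)|:(x,y)\ge r\}\longrightarrow0\qquad(r\to\infty).
\end{equation}

\subsection{The Patterson--Sullivan measure}
We use the following facts from \cite[Theorem 2.3]{BHM} and \cite[Section 2]{BP}. One has $\#\{\gamma:|\gamma|\le r\}\asymp e^{Qr}$. The measure $\nu$ satisfies \eqref{ahlfors}, is ergodic, and
\begin{equation}\label{RN}
J_\gamma(\xi):=\frac{d\gamma_*\nu}{d\nu}(\xi)=e^{Q\beta_\xi(o,\gamma o)} .
\end{equation}
Every finite measure on $\partial X$ with the Radon--Nikodym derivatives \eqref{RN} is a multiple of $\nu$.

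For $x\in\ol X$, the set $\{\eta\in\partial X:(x,\eta)\ge r\}$ has diameter at most $e^{-\epsilon(r-\delta)}$, by \eqref{hyp}. Hence
\begin{equation}\label{shadow}
\nu\{\eta:(x,\eta)\ge r\}\le Ce^{-Qr}.
\end{equation}

\subsection{Equidistribution}
The next lemma is a two-sided form of Patterson's construction.

\begin{lemma}\label{lem:equi}
The weights \eqref{patterson} are admissible, and $P_n\asymp n$ for $n\ge1$.
\end{lemma}

\begin{proof}
The growth estimate gives $P_n\asymp n$, and (A1) follows. Let $\mathfrak m$ be a weak limit point of the measures in (A2). It is carried by $\partial X\times\partial X$, since $P_n\to\infty$. Fix $h\in\Gamma$ and $f,g\in C(\ol X)$. The function $b(x)=2(x,ho)-|h|$ is continuous on $\ol X$, and $|h^{-1}\gamma|=|\gamma|-b(\gamma o)$. Substituting $h^{-1}\gamma$ for $\gamma$ gives
\[
\sum_\gamma\mu_n(\gamma)f(h\gamma o)g(\gamma^{-1}o)
=\frac1{P_n}\sum_{|h^{-1}\gamma|\le n}e^{-Q|\gamma|}e^{Qb(\gamma o)}f(\gamma o)g(\gamma^{-1}ho).
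\]
Replacing the range of summation by $|\gamma|\le n$ changes the right side by $O(1/P_n)$. Also $g(\gamma^{-1}ho)-g(\gamma^{-1}o)\to0$ as $|\gamma|\to\infty$, by \eqref{osc}. In the limit,
\[
\int f(h\xi)g(\eta)\,d\mathfrak m=\int e^{Q\beta_\xi(o,ho)}f(\xi)g(\eta)\,d\mathfrak m .
\]
So for $g\ge0$ the measure $f\mapsto\int f\otimes g\,d\mathfrak m$ satisfies \eqref{RN}, and is a multiple of $\nu$. Thus $\mathfrak m=\nu\otimes\mathfrak m'$ for a probability measure $\mathfrak m'$. Since $\mu_n$ is symmetric, $\mathfrak m'=\nu$.
\end{proof}

\section{The intertwiner and the spaces $\E_{z,a}$}\label{sec:inter}

In this section $t=\Re z>0$.

\subsection{The kernel}
For real $z$, the facts in this subsection are in \cite{BP}. Put $k_z(x,\eta)=e^{(1-2z)Q(x,\eta)}$ for $x\in\ol X$ and $\eta\in\partial X\setminus\{x\}$. Summing \eqref{shadow} over the sets $\{r+j\le(x,\eta)<r+j+1\}$, $j\ge0$, gives
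\begin{equation}\label{tail}
\int_{\{(x,\eta)\ge r\}}|k_z(x,\eta)|\,d\nu(\eta)\le C_te^{-2tQr}\qquad(x\in\ol X,\ r\ge0).
\end{equation}
By Schur's test, $\I_z$ is bounded on $L^2$. For bounded $v$ we define $\I_zv(x)=\int k_z(x,\eta)v(\eta)\,d\nu(\eta)$ on all of $\ol X$. This function is continuous: if we multiply $k_z$ by a compactly supported continuous function of $(x,\eta)\in[0,\infty)$, we get a continuous kernel on $\ol X\times\partial X$, and \eqref{tail} bounds the error uniformly. In particular $\sigma_t$ is a strictly positive continuous function on $\ol X$.

By \eqref{conf}, $k_z(\xi,\eta)=(J_\gamma(\xi)J_\gamma(\eta))^{\frac12-z}k_z(\gamma^{-1}\xi,\gamma^{-1}\eta)$. A change of variables then gives
\begin{equation}\label{intertwine}
\I_z\pi_z(\gamma)=\pi_{-z}(\gamma)\I_z,\qquad \pi_z(\gamma)^*=\pi_{-\bar z}(\gamma^{-1}).
\end{equation}
Hence, for real $t>0$, the Hermitian form $\langle v,\I_tw\rangle$ is $\pi_t$-invariant.

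By \eqref{flip}, $\beta_{\gamma\eta}(o,\gamma o)=|\gamma|-2(\gamma^{-1}o,\eta)$. The substitution $\xi=\gamma\eta$ therefore yields
\begin{equation}\label{coef}
e^{(\frac12-z)Q|\gamma|}\langle\pi_z(\gamma)v,w\rangle=\int k_z(\gamma^{-1}o,\eta)\,v(\eta)\,\ol{w(\gamma\eta)}\,d\nu(\eta).
\end{equation}
For $v=w=\one$ this reads
\begin{equation}\label{spherical}
\phi_t(\gamma)=e^{(t-\frac12)Q|\gamma|}\sigma_t(\gamma^{-1}o).
\end{equation}

\subsection{The Hilbert spaces}

\begin{lemma}\label{lem:ext}
For $a\in[0,2]$, the operators $\I_z$ and $|\I_z|^a$ extend to bounded maps $\E_{z,a}\to L^2$. Both extensions are injective if $a>0$.
\end{lemma}

\begin{proof}
The case $a=0$ is clear. For $a>0$, the map $v\mapsto|\I_z|^{a/2}v$ identifies $\E_{z,a}$ isometrically with $(\ker\I_z)^\perp$. Let $\I_z=U|\I_z|$ be the polar decomposition. Under this identification the two maps become $U|\I_z|^{1-a/2}$ and $|\I_z|^{a/2}$. Both are bounded and injective on $(\ker\I_z)^\perp$.
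\end{proof}

The next lemma is an instance of the Heinz inequality.

\begin{lemma}\label{lem:interp}
Let $f\in\mathbb C[\Gamma]$ and $M=\max\{\|\pi_z(f)\|_{L^2\to L^2},\|\pi_{-z}(f)\|_{L^2\to L^2}\}$. For every $a\in[0,2]$, the operator $\pi_z(f)$ acts on $\E_{z,a}$ with norm at most $M$.
\end{lemma}

\begin{proof}
We may assume $a>0$. Let $T=\pi_z(f)$. Then $\|Tv\|_2\le M\|v\|_2$, and $\|\I_zTv\|_2\le M\|\I_zv\|_2$ by \eqref{intertwine}. For $\varepsilon>0$, the positive invertible operator $B=(|\I_z|^2+\varepsilon)^{1/2}$ thus satisfies $\|BTB^{-1}\|\le M$. The entire function $\zeta\mapsto B^\zeta TB^{-\zeta}$ is bounded on the strip $0\le\Re\zeta\le1$. It has norm at most $M$ on both boundary lines, because $B^{iy}$ is unitary for real $y$. By the three lines theorem, $\|B^{a/2}Tv\|_2\le M\|B^{a/2}v\|_2$. Now let $\varepsilon\to0$.
\end{proof}

\section{Positivity of Riesz kernels of small order}\label{sec:pos}

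Here $(Z,\rho,\nu)$ is as in Theorem \ref{thm:riesz}, $I_s$ is the operator with kernel $\rho^{2s-D}$, and constants depend only on $D$ and $K$. The upper bound in \eqref{ahlfors} holds for all $r>0$.

We write $I_s$ as a sum of averaging operators, one for each scale. These need not be positive. However, a component of $v$ that oscillates at a given scale contributes positively at \emph{every} finer scale, while the errors it causes are concentrated near its own scale. The gain is of order $1/s$ and the loss is bounded.

\subsection{Dyadic cubes}
The measure $\nu$ is doubling, so Christ's theorem \cite[Theorem 11]{Ch} applies. It gives $\lambda\in(0,1)$, $\kappa>0$ and, for $n\ge1$, families $\mathcal D_n$ of disjoint open sets, called cubes, with the following properties. Each $\mathcal D_n$ covers $Z$ up to a null set, and each cube of $\mathcal D_{n+1}$ lies in a cube of $\mathcal D_n$. With $r_n=\lambda^n$, every $\Theta\in\mathcal D_n$ has diameter at most $Cr_n$, contains a ball of radius $cr_n$, and satisfies
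\begin{equation}\label{thin}
\nu\{\xi\in\Theta:\rho(\xi,Z\setminus\Theta)\le\tau r_n\}\le C\tau^\kappa\nu(\Theta)\qquad(\tau>0).
\end{equation}
All constants depend only on the doubling constant. By \eqref{ahlfors}, $\nu(\Theta)\ge cr_n^D$, so $\mathcal D_n$ is finite. We put $\mathcal D_0=\{Z\}$, $r_0=1$ and $\theta=\frac12\min(\kappa,1)$.

Let $E_n$ be the conditional expectation onto the functions that are constant on the cubes of $\mathcal D_n$. Put $\Delta_0=E_0$ and $\Delta_j=E_j-E_{j-1}$ for $j\ge1$. These are mutually orthogonal projections. Their sum is the identity, since the diameters of the cubes tend to $0$. For $s\in\mathbb R$ and $v\in L^2$ set
\[
\|v\|_{(s)}^2=\sum_{j\ge0}r_j^{-2s}\|\Delta_jv\|_2^2,\qquad
q_n(v)=\Big(r_n^{-D}\iint_{\{\rho<r_n\}}|v(\xi)-v(\eta)|^2\,d\nu\,d\nu\Big)^{1/2}.
\]
Each $q_n$ is a seminorm, and $q_n(v)\le C\|v\|_2$.

\begin{lemma}\label{lem:low}
For all $n\ge0$, \ $q_n(E_nv)\le C\sum_{j\le n}\lambda^{\theta(n-j)}\|\Delta_jv\|_2$.
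\end{lemma}

\begin{proof}
Let $j\le n$ and $u=\Delta_jv$. Let $L$ be the union, over $\Theta\in\mathcal D_j$, of the sets $\{\xi\in\Theta:\rho(\xi,Z\setminus\Theta)\le r_n\}$. The function $u$ is constant on each such $\Theta$. So, outside a null set, the conditions $\rho(\xi,\eta)<r_n$ and $u(\xi)\ne u(\eta)$ force $\xi,\eta\in L$. By \eqref{ahlfors}, and by \eqref{thin} with $\tau=\lambda^{n-j}$,
\[
q_n(u)^2\le4K\int_L|u|^2\,d\nu\le C\lambda^{\kappa(n-j)}\|u\|_2^2 .
\]
Take square roots and sum over $j$.
\end{proof}

We include the standard comparison with Sobolev norms.

\begin{lemma}\label{lem:sob}
For $0<s<\theta$, the norms $\|\cdot\|_{(s)}$ and $\|\cdot\|_{H^s}$ are equivalent, and so are $\|\cdot\|_{(-s)}$ and $\|\cdot\|_{H^{-s}}$. The constants depend only on $s,D,K$.
\end{lemma}

\begin{proof}
Summing a geometric series shows that $\|v\|_{H^s}^2\le C\|v\|_2^2+C\sum_nr_n^{-2s}q_n(v)^2$. By Lemma \ref{lem:low} and the bound $q_n(v-E_nv)\le C\sum_{j>n}\|\Delta_jv\|_2$,
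\[
r_n^{-s}q_n(v)\le C\sum_{j\le n}\lambda^{(\theta-s)(n-j)}r_j^{-s}\|\Delta_jv\|_2+C\sum_{j>n}\lambda^{s(j-n)}r_j^{-s}\|\Delta_jv\|_2 .
\]
Young's convolution inequality gives $\|v\|_{H^s}\le C_s\|v\|_{(s)}$. Conversely,
\begin{align*}
\|\Delta_{j+1}v\|_2^2\le\|v-E_jv\|_2^2
&=\sum_{\Theta\in\mathcal D_j}\frac1{2\nu(\Theta)}\iint_{\Theta\times\Theta}|v(\xi)-v(\eta)|^2\,d\nu\,d\nu\\
&\le Cr_j^{-D}\iint_{\{\rho\le Cr_j\}}|v(\xi)-v(\eta)|^2\,d\nu\,d\nu .
\end{align*}
Multiplying by $r_{j+1}^{-2s}$ and summing gives $\|v\|_{(s)}\le C\|v\|_{H^s}$. The second assertion follows because $\|\cdot\|_{(-s)}$ is dual to $\|\cdot\|_{(s)}$.
\end{proof}

\subsection{Truncating the kernel}
Let $0<s\le D/4$, so that $b=D-2s\in[D/2,D]$. For $n\ge0$ let $A_n$ be the operator with the symmetric kernel
\[
\alpha_n(\xi,\eta)=r_n^{-2s}\Big(\max\{\rho(\xi,\eta),r_{n+1}\}^{-b}-\max\{\rho(\xi,\eta),r_n\}^{-b}\Big).
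\]
Since $\rho\le1$, the series telescopes off the diagonal: $\rho^{-b}=1+\sum_{n\ge0}r_n^{2s}\alpha_n$. Directly from the formula, with constants independent of $s$,
\begin{gather}
cr_n^{-D}\one_{\{\rho\le r_{n+1}\}}\le\alpha_n\le Cr_n^{-D}\one_{\{\rho<r_n\}},\label{size}\\
|\alpha_n(\xi,\eta)-\alpha_n(\xi,\eta')|\le Cr_n^{-D-1}\rho(\eta,\eta').\label{lip}
\end{gather}
By \eqref{size} and \eqref{ahlfors}, the function $m_n=A_n\one$ satisfies $c\le m_n\le C$. Schur's test gives $\|A_n\|\le C$. Hence
\begin{equation}\label{decomp}
I_s=E_0+\sum_{n\ge0}r_n^{2s}A_n,
\end{equation}
and the series converges in operator norm.

\begin{lemma}\label{lem:high}
For $j>n$, \ $\|A_n\Delta_j\|\le C\lambda^{j-n}$.
\end{lemma}

\begin{proof}
Choose a point $\eta_\Theta$ in each $\Theta\in\mathcal D_{j-1}$. The function $u=\Delta_jv$ has integral zero on each such cube, so
\[
A_nu(\xi)=\sum_{\Theta\in\mathcal D_{j-1}}\int_\Theta\big(\alpha_n(\xi,\eta)-\alpha_n(\xi,\eta_\Theta)\big)u(\eta)\,d\nu(\eta).
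\]
By \eqref{lip}, the difference is at most $C\lambda^{j-n}r_n^{-D}$ in absolute value. By \eqref{size} and $j-1\ge n$, it vanishes unless $\rho(\xi,\eta)\le Cr_n$. Schur's test completes the proof.
\end{proof}

\subsection{The estimate at one scale}
Put $e_n(v)=\sum_{j\ge0}\lambda^{\theta|j-n|}\|\Delta_jv\|_2$.

\begin{prop}\label{prop:scale}
For $0<s\le D/4$, $n\ge0$ and $v\in L^2$,
\[
c\|E_nv\|_2^2-Ce_n(v)^2\le\langle A_nv,v\rangle\le C\|E_nv\|_2^2+Ce_n(v)^2,
\]
with constants independent of $s$ and $n$.
\end{prop}

\begin{proof}
Write $u=E_nv$, $w=v-u=\sum_{j>n}\Delta_jv$ and $e=e_n(v)$. Then
\[
\langle A_nv,v\rangle=\langle A_nu,u\rangle+2\Re\langle A_nw,u\rangle+\langle A_nw,w\rangle .
\]
As $\alpha_n$ is symmetric,
\[
\langle A_nu,u\rangle=\int m_n|u|^2\,d\nu-\frac12\iint\alpha_n(\xi,\eta)|u(\xi)-u(\eta)|^2\,d\nu\,d\nu .
\]
The double integral is at most $Cq_n(u)^2\le Ce^2$, by \eqref{size} and Lemma \ref{lem:low}.

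Lemma \ref{lem:high} gives $\|A_nw\|_2\le Ce$. Since $A_n$ is self-adjoint, it also gives, for $i,j>n$,
\[
|\langle A_n\Delta_iv,\Delta_jv\rangle|\le C\lambda^{\max(i,j)-n}\|\Delta_iv\|_2\|\Delta_jv\|_2
\le C\lambda^{\theta(i-n)}\lambda^{\theta(j-n)}\|\Delta_iv\|_2\|\Delta_jv\|_2 .
\]
Thus $|\langle A_nw,w\rangle|\le Ce^2$. Altogether,
\[
\Big|\langle A_nv,v\rangle-\int m_n|u|^2\,d\nu\Big|\le Ce\|u\|_2+Ce^2 .
\]
Let $c_0$ be the uniform lower bound of the $m_n$. The inequality $Ce\|u\|_2\le\frac{c_0}2\|u\|_2^2+\frac{C^2}{2c_0}e^2$ finishes the proof.
\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of Theorem \ref{thm:riesz}]
Let $0<s\le\min(\theta/2,D/4)$. Since $\|E_nv\|_2^2=\sum_{j\le n}\|\Delta_jv\|_2^2$,
\[
\sum_nr_n^{2s}\|E_nv\|_2^2=\sum_j\|\Delta_jv\|_2^2\sum_{n\ge j}r_n^{2s}=\frac{\|v\|_{(-s)}^2}{1-\lambda^{2s}} .
\]
On the other hand $r_n^s\le\lambda^{-s|j-n|}r_j^s$, so
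\[
r_n^se_n(v)\le\sum_j\lambda^{\theta|j-n|/2}\,r_j^s\|\Delta_jv\|_2 .
\]
By Young's inequality, $\sum_nr_n^{2s}e_n(v)^2\le C\|v\|_{(-s)}^2$, with $C$ independent of $s$. Finally $0\le\langle E_0v,v\rangle\le\|v\|_{(-s)}^2$. Inserting Proposition \ref{prop:scale} into \eqref{decomp}, we obtain
\[
\Big(\frac c{1-\lambda^{2s}}-C\Big)\|v\|_{(-s)}^2\le\langle I_sv,v\rangle\le\Big(\frac C{1-\lambda^{2s}}+C\Big)\|v\|_{(-s)}^2 .
\]
As $1-\lambda^{2s}\asymp s$, there is $s_0=s_0(D,K)\le\min(\theta/2,D/4)$ such that
\begin{equation}\label{coercive}
\frac cs\|v\|_{(-s)}^2\le\langle I_sv,v\rangle\le\frac Cs\|v\|_{(-s)}^2\qquad(0<s\le s_0).
\end{equation}
The left side is strictly positive for $v\neq0$, and Lemma \ref{lem:sob} converts \eqref{coercive} into the stated inequality.
\end{proof}

\section{Spectral estimates and decay of coefficients}\label{sec:spec}

We return to the good action of $\Gamma$.

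\subsection{The spectral inequality}
For $a=0$ the following estimate is due to Boyer \cite{Boy}. We include a short proof.

\begin{prop}\label{prop:RD}
Let $t=\Re z>0$ and $a\in[0,2]$. For all $m\ge0$ and $v,w\in\E_{z,a}$,
\[
\sum_{\gamma\in S_m}|\langle\pi_z(\gamma)v,w\rangle_{z,a}|^2\le C_te^{2tQm}\|v\|_{z,a}^2\|w\|_{z,a}^2 .
\]
\end{prop}

\begin{proof}
By duality in $\ell^2(S_m)$, the estimate says that $\|\pi_z(f)\|\le C_te^{tQm}\|f\|_{\ell^2}$ on $\E_{z,a}$ for all $f$ supported in $S_m$. By Lemma \ref{lem:interp}, it is enough to prove it on $L^2$, for $\pi_z$ and $\pi_{-z}$.

For $\gamma\in S_m$ and $0\le l\le m$, let $B_l(\gamma)=\{\xi:l\le(\xi,\gamma o)<l+1\}$. These sets partition $\partial X$, and $|\beta_\xi(o,\gamma o)-(2l-m)|\le2$ on $B_l(\gamma)$. Since $\pi_0$ is unitary,
\begin{equation}\label{annuli}
|\langle\pi_{\pm z}(\gamma)v,w\rangle|\le C_t\sum_{l=0}^me^{\pm tQ(2l-m)}\|v\one_{\gamma^{-1}B_l(\gamma)}\|_2\,\|w\one_{B_l(\gamma)}\|_2 .
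\end{equation}

We claim that, for fixed $\xi,\eta,l,m$, at most $C$ elements $\gamma\in S_m$ satisfy both $\xi\in B_l(\gamma)$ and $\gamma\eta\in B_l(\gamma)$. On rough geodesics from $o$ to points close to $\xi$ and $\eta$, choose $x,y\in X$ with
\[
d(o,x)\le l+C,\quad(x,\xi)\ge l-C,\quad d(o,y)\le m-l+C,\quad(y,\eta)\ge m-l-C .
\]
Let $\gamma$ be such an element. By \eqref{flip}, $(\eta,\gamma^{-1}o)\ge m-l-1$. So \eqref{hyp} gives $(x,\gamma o)\ge l-C$ and $(y,\gamma^{-1}o)\ge m-l-C$. The latter implies $d(o,\gamma y)=d(\gamma^{-1}o,y)\le l+C$. By \eqref{flip} again, $(\gamma y,\gamma o)\ge m-d(o,y)\ge l-C$. Hence $(x,\gamma y)\ge l-C$, and therefore $d(x,\gamma y)\le C$. The claim follows because the action is proper and cocompact.

By the claim and Fubini's theorem,
\[
\sum_{\gamma\in S_m}\|v\one_{\gamma^{-1}B_l(\gamma)}\|_2^2\,\|w\one_{B_l(\gamma)}\|_2^2\le C\|v\|_2^2\|w\|_2^2 .
\]
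Now apply Minkowski's inequality to \eqref{annuli}, and use $\sum_{l=0}^me^{\pm tQ(2l-m)}\le C_te^{tQm}$.
\end{proof}

\subsection{Coefficients of continuous vectors}

\begin{lemma}\label{lem:decay}
Let $t=\Re z>0$ and $a=0$. Let $v\in C(\partial X)$ and $w\in C(\ol X)$, and let $\Phi$ be attached to $v$ and $w|_{\partial X}$. Then $\Phi$ is bounded, and
\[
\Phi(\gamma)-\I_zv(\gamma^{-1}o)\,\ol{w(\gamma o)}\longrightarrow0\qquad(|\gamma|\to\infty).
\]
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{coef} and \eqref{tail}. By \eqref{coef}, the difference equals
\[
\int k_z(\gamma^{-1}o,\eta)\,v(\eta)\,\ol{\big(w(\gamma\eta)-w(\gamma o)\big)}\,d\nu(\eta).
\]
Where $(\gamma^{-1}o,\eta)\le|\gamma|/2$, we have $(\gamma\eta,\gamma o)\ge|\gamma|/2$ by \eqref{flip}. On the rest of the boundary we use \eqref{tail}. The difference is thus at most
\[
C_t\|v\|_\infty\big(\mathrm{osc}_w(|\gamma|/2)+\|w\|_\infty e^{-tQ|\gamma|}\big),
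\]
which tends to $0$ by \eqref{osc}.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The limit theorem}

\begin{proof}[Proof of Theorem \ref{thm:law}]
\textbf{Step 1: a uniform bound.}
Let $\Phi,\Phi^\infty$ be as in \eqref{Phi}. By Proposition \ref{prop:RD}, $\sum_{S_m}|\Phi|^2\le C_ze^{Qm}\|v\|_{z,a}^2\|w\|_{z,a}^2$. With (A1) and Lemma \ref{lem:ext}, this gives
\begin{equation}\label{unif}
\sup_n\|\Phi\|_{L^2(\mu_n)}+\|\Phi^\infty\|_{L^2(\nu\otimes\nu)}\le C'\|v\|_{z,a}\|w\|_{z,a},
\end{equation}
where $C'$ depends only on the action, $z$, $a$ and the sequence $(\mu_n)$.

\textbf{Step 2: continuous vectors.}
Suppose that all $a_j$ are $0$ and all $v_j,w_j$ are continuous. Extend each $w_j$ continuously to $\ol X$. The function $\Psi_j(x,y)=\I_{z_j}v_j(y)\,\ol{w_j(x)}$ is continuous on $\ol X\times\ol X$, and it restricts to $\Phi_j^\infty$ on $\partial X\times\partial X$.

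By (A2), the $\mu_n$-mass of each finite subset of $\Gamma$ tends to $0$. The $\Phi_j$ are bounded, and $F$ is uniformly continuous on compact sets. So Lemma \ref{lem:decay} lets us replace $\Phi_j(\gamma)$ by $\Psi_j(\gamma o,\gamma^{-1}o)$ without changing the limit. The conclusion then follows from (A2).

\textbf{Step 3: arbitrary vectors.}
Let $\varepsilon>0$. First approximate $v_j,w_j$ in $\E_{z_j,a_j}$ by vectors $v,w\in L^2$. The pair \eqref{Phi} attached to $(z_j,a_j,v,w)$ is the same as the pair attached to $(z_j,0,v,|\I_{z_j}|^{a_j}w)$. Next approximate $v$ and $|\I_{z_j}|^{a_j}w$ in $L^2$ by continuous functions. The pair \eqref{Phi} is sesquilinear in the vectors, so \eqref{unif} applies to both approximations. We obtain pairs $\tilde\Phi_j,\tilde\Phi_j^\infty$ as in Step 2 with
\[
\sum_j\Big(\sup_n\|\Phi_j-\tilde\Phi_j\|_{L^2(\mu_n)}+\|\Phi_j^\infty-\tilde\Phi_j^\infty\|_{L^2(\nu\otimes\nu)}\Big)\le\varepsilon .
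\]

Fix a metric on the compact space $\ol X\times\ol X$, and give $\ol X\times\ol X\times\mathbb C^N$ the product metric. Let $\Lambda_n$ be the law of $(\gamma o,\gamma^{-1}o,(\Phi_j(\gamma))_j)$ under $\mu_n$, and let $\Lambda$ be the law of $(\xi,\eta,(\Phi_j^\infty(\xi,\eta))_j)$ under $\nu\otimes\nu$. Define $\tilde\Lambda_n$ and $\tilde\Lambda$ in the same way.

For probability measures with finite second moments on a Polish space, convergence in the Wasserstein distance $W_2$ is equivalent to convergence of the integrals of all continuous functions of at most quadratic growth \cite[Definition 6.8 and Theorem 6.9]{Vi}. So $W_2(\tilde\Lambda_n,\tilde\Lambda)\to0$ by Step 2. The obvious couplings give $W_2(\Lambda_n,\tilde\Lambda_n)+W_2(\tilde\Lambda,\Lambda)\le\varepsilon$. Hence $\limsup_nW_2(\Lambda_n,\Lambda)\le\varepsilon$ for every $\varepsilon$, which proves the first assertion. The choice $F(x,y,u)=f(x)g(y)u_1\ol{u_2}$ gives \eqref{schur}.
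\end{proof}

\subsection{Irreducibility}

\begin{lemma}\label{lem:irr}
If $\I_z:\E_{z,a}\to L^2$ is injective, then $(\pi_z,\E_{z,a})$ is irreducible.
\end{lemma}

\begin{proof}
Let $V$ be a closed invariant subspace, $v\in V$ and $w\in V^\perp$. The coefficient $\Phi$ of $v,w$ vanishes identically. So \eqref{schur}, with the weights \eqref{patterson}, gives $\|\I_zv\|_2\,\||\I_z|^aw\|_2=0$. The map $|\I_z|^a$ is injective on $\E_{z,a}$, by Lemma \ref{lem:ext} if $a>0$ and trivially if $a=0$. Hence $v=0$ or $w=0$.
\end{proof}

\subsection{The unitary complementary series}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:riesz} to $(\partial X,\rho,\nu)$ and put $t_0=s_0/D$. Since $\I_t=I_{tD}$, part (1) follows.

The form $\langle v,\I_tw\rangle$ is $\pi_t$-invariant, so $\pi_t$ is unitary on $\HH_t=\E_{t,1}$. This space contains $L^2$ by (1), so it is infinite dimensional. Irreducibility follows from Lemmas \ref{lem:ext} and \ref{lem:irr}. This proves (2).

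For (3), apply \eqref{schur} with $a_1=a_2=1$ and with $g/(\sigma_t\sigma_{t'})\in C(\ol X)$ in place of $g$. Then use \eqref{spherical} and $|\I_t|=\I_t$, $|\I_{t'}|=\I_{t'}$.
\end{proof}

\begin{remark}
The proof of (3) works for all parameters at which the intertwiner is positive. Without positivity, the same formula holds on $\E_{t,1}$ for every $t>0$, with the invariant Hermitian form $\langle v,\I_tw\rangle$ in place of the inner product. To see this, replace $w$ by $\mathrm{sgn}(\I_t)w$ in \eqref{schur}, and likewise for $w'$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:irr}]
(1) Combine Lemmas \ref{lem:ext} and \ref{lem:irr}.

(2) Let $0<t\le t_0$. Since $\I_t$ is injective on $L^2$, Lemma \ref{lem:irr} shows that $(\pi_t,L^2)$ is irreducible. By \eqref{intertwine}, the orthogonal complement of a $\pi_{-t}$-invariant subspace is $\pi_t$-invariant. So $(\pi_{-t},L^2)$ is irreducible too.

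Let $\frac1p=\frac12+t$ and $\frac1q=\frac12-t$. Boyer and Paoli \cite[Theorem 1 and Section 3]{BPa} prove that $\I_t:L^p\to L^q$ is bounded, and that $(\pi_t,L^p)$ and $(\pi_{-t},L^q)$ are irreducible if it is injective. Suppose $v\in L^p$ and $\I_tv=0$. Take $v_n\in L^2$ converging to $v$ in $L^p$. Then $\langle\I_tv_n,v_n\rangle\to0$, so $\Delta_jv_n\to0$ for each $j$, by \eqref{coercive}. Each $\Delta_j$ is continuous on $L^p$. Hence $E_jv=0$ for all $j$, and $v=0$.

(3) By Theorem \ref{thm:main}(1) and Lemma \ref{lem:sob}, the $L^2$-pairing identifies $H^{tD}$ with the antidual of $\HH_t$. Under this identification, $\I_t$ is the Riesz isomorphism of the Hilbert space $\HH_t$. It intertwines $\pi_t$ and $\pi_{-t}$, and we conclude by Theorem \ref{thm:main}(2).
\end{proof}

\subsection{Decay and rigidity}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
In this proof, constants may depend on the parameters and on the vectors.

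(1) We have $\varphi_t(\gamma)=\langle\pi_t(\gamma)\one,\sigma_t\rangle\asymp\phi_t(\gamma)\asymp e^{-(\frac12-t)Q|\gamma|}$, by \eqref{spherical}. Hence $\varphi_t\in\ell^p$ for $p>p_t$, and $\sum_{|\gamma|\le m}\varphi_t(\gamma)^2\ge ce^{2tQm}$. For a coefficient of a tempered representation this sum grows at most polynomially, because hyperbolic groups have property RD \cite{dlH}. So $\HH_t$ is not tempered.

Let $v,w\in\HH_t$ be non-zero, and let $\mu_n$ be given by \eqref{patterson}. By Lemma \ref{lem:ext}, $\Phi^\infty\neq0$. Apply Theorem \ref{thm:law} to a function $F(u)$ with values in $[0,1]$, compact support in $\mathbb C\setminus\{0\}$ and $\iint F(\Phi^\infty)\,d\nu\,d\nu>0$. We obtain a set $G\subset\Gamma$ such that
\begin{equation}\label{goodset}
\liminf_n\mu_n(G)>0\quad\text{and}\quad|\langle\pi_t(\gamma)v,w\rangle_{\HH_t}|\asymp e^{-(\frac12-t)Q|\gamma|}\quad\text{for }\gamma\in G .
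\end{equation}
Then $\sum_{\gamma\in G}|\langle\pi_t(\gamma)v,w\rangle_{\HH_t}|^{p_t}\ge cP_n\mu_n(G)$ for all $n$, and the right side tends to infinity.

(2) Mark the objects of the second action with $\dagger$. The function $\varphi^\dagger_{t^\dagger}$ is a non-zero coefficient of $\HH_t$, so $p_{t^\dagger}\ge p_t$ by (1). By symmetry, $t=t^\dagger$.

Rescale both metrics so that $Q=Q^\dagger=1$. Applying \eqref{goodset} to $\varphi_t^\dagger$, we find an integer $M$ with $\big||\gamma|-|\gamma|^\dagger\big|\le M$ on $G$. As $P_n\asymp n\asymp P^\dagger_{n+M}$, it follows that $\one_G\,\mu_n\le C\mu^\dagger_{n+M}$.

The orbit maps identify both boundaries with $\partial\Gamma$. On $\Gamma\cup\partial\Gamma$ we have $\mu_n\to\nu$ and $\mu_n^\dagger\to\nu^\dagger$. A weak limit point of $\one_G\,\mu_n$ is therefore a non-zero measure dominated by $\nu$ and by $C\nu^\dagger$. Thus the ergodic measures $\nu$ and $\nu^\dagger$ are not mutually singular, so they are equivalent. Hence $\pi_0$ and $\pi_0^\dagger$ are unitarily equivalent.

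Garncarek \cite[Section 7]{Ga} proved that two left-invariant hyperbolic metrics on $\Gamma$, both quasi-isometric to a word metric, are roughly similar if their boundary representations are equivalent. We apply this to the two orbit pseudometrics, increased by $1$ off the diagonal. It shows that $|\gamma|-L|\gamma|^\dagger$ is bounded for some $L>0$. The growth rates are equal, so $L=1$.
\end{proof}

\appendix
\section{Failure of positivity}

\begin{proof}[Proof of Proposition \ref{prop:example}]
\textbf{The action.}
Let $m\ge2$ and $G=\mathbb Z/m\times\mathbb Z/2$, written multiplicatively. Let $\chi:G\to\{\pm1\}$ be the character with kernel $\mathbb Z/m$. Put $\omega=2/(3m-1)$, and define $\ell$ on $G$ by $\ell(1)=0$ and
\[
e^{-\ell(g)}=\omega\ \text{ if }\chi(g)=-1,\qquad e^{-\ell(g)}=\omega/2\ \text{ if }\chi(g)=1,\ g\ne1 .
\]
Then $\sum_{g\ne1}e^{-\ell(g)}=1$. Since $\omega\le\frac12$, the two non-zero values of $\ell$ have ratio at most $2$, so $\ell$ is a length function.

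Let $\Gamma=G_1*G_2$ be the free product of two copies of $G$; it is virtually free. Let $|\gamma|$ be the sum of the $\ell$-lengths of the syllables of $\gamma$. Take $X=\Gamma$ with the corresponding left-invariant metric, and $o=1$. This space is proper, roughly geodesic and hyperbolic, and $\partial X$ is the set of infinite reduced words.

Two words beginning in different factors have Gromov product $0$. Two words beginning with $ug$ and $ug'$, where $g\ne g'$ are syllables from the same factor, have Gromov product
\[
|u|+\tfrac12\big(\ell(g)+\ell(g')-\ell(g^{-1}g')\big).
\]
In particular the product extends continuously to $\ol X$. Consider three distinct boundary points. If they branch into three syllables of one factor after a common prefix, their mutual products differ by at most $\frac32\log2$. Otherwise the two smallest products are equal. In both cases $e^{-(\cdot,\cdot)/2}$ satisfies the triangle inequality, so $X$ is $\frac12$-good.

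The relation $\sum_{g\ne1}e^{-\ell(g)}=1$ gives $Q=1$, hence $D=2$. The probability measure that gives mass $\frac12e^{-|u|}$ to the cylinder of each non-empty word $u$ satisfies \eqref{RN}, so it is $\nu$.

\textbf{A vector of negative energy.}
Let $Y_i$ be the set of infinite words beginning in $G_i$, so that $\nu(Y_i)=\frac12$. For $g\in G_1$ put
\[
v_g=\pi_t(g)\one_{Y_2}=e^{(\frac12+t)\ell(g)}\one_{gY_2},\qquad\psi(g)=4\langle v_g,\I_tv_1\rangle .
\]
By invariance of the form, $4\langle v_g,\I_tv_{g'}\rangle=\psi(g'^{-1}g)$. For $g\ne1$ the kernel equals $1$ on $gY_2\times Y_2$, so
\[
\psi(g)=e^{-(\frac12-t)\ell(g)}\le\omega^{\frac12-t}.
\]

To bound $\psi(1)$, note that $\one_{Y_1}=\sum_{g\ne1}e^{-(\frac12+t)\ell(g)}v_g$, and that $4\langle\one_{Y_1},\I_t\one_{Y_1}\rangle=\psi(1)$ by the symmetry between the two factors. We also have
\[
\sum_{g\ne1}e^{-(1+2t)\ell(g)}\le\omega^{2t},\qquad\sum_{g\ne1}e^{-(\frac12+t)\ell(g)}\le(2/\omega)^{\frac12-t}.
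\]
Separating the diagonal terms from the others, we get
\[
\psi(1)\le\omega^{2t}\psi(1)+\omega^{\frac12-t}(2/\omega)^{1-2t},\qquad\text{so}\qquad\psi(1)\le\frac{2\,\omega^{t-\frac12}}{1-\omega^{2t}} .
\]

Now let $v=\sum_{g\in G_1}\chi(g)v_g$. Using $m\omega\ge\frac23$, we find
\begin{align*}
\frac4{|G|}\langle v,\I_tv\rangle=\sum_{g\in G_1}\chi(g)\psi(g)
&=\psi(1)+(m-1)(\omega/2)^{\frac12-t}-m\,\omega^{\frac12-t}\\
&\le\omega^{-\frac12-t}\Big(\frac{2\,\omega^{2t}}{1-\omega^{2t}}-\frac23\big(1-2^{t-\frac12}\big)\Big).
\end{align*}
For fixed $t\in(0,\frac12)$, this is negative when $m$ is large.
\end{proof}

\end{document}
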